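\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate,indentfirst,titlesec,hyperref}

\renewcommand\thesubsection{\thesection.\Alph{subsection}}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection}{0.3em}{}[]

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Alp}{\operatorname{Alp}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rey}{\operatorname{Rey}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSp}{\operatorname{PSp}}
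\newcommand{\rO}{\operatorname{O}}
\newcommand{\group}[1]{\langle#1\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\tbG}{\tilde{\mathbf{G}}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\tY}{\tilde{Y}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\ts}{\tilde{s}}
\newcommand{\hA}{\hat{A}}
\newcommand{\oA}{\bar{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fS}{\mathfrak{S}}

\begin{document}

\title{The inductive blockwise Alperin weight condition for all finite simple groups and all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

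\begin{abstract}
Starting from the numerical form of the blockwise Alperin weight conjecture, proved in a recent preprint of OpenAI, we verify the inductive blockwise Alperin weight condition for every finite non-abelian simple group and every prime.
Nothing is assumed about decomposition matrices.
The new cases are the groups of types $D_n$, ${}^2D_n$, $E_6$, ${}^2E_6$, $E_7$ and $E_8$.
\end{abstract}

\section{Introduction}\label{sec:intro}

In \cite{Al87}, Alperin predicted that the simple modules of a block can be counted locally.
The notation is explained in \S\ref{subsec:general}.

\begin{conj}[Alperin]
Every $\ell$-block $b$ of a finite group satisfies $|\IBr(b)|=|\Alp(b)|$.
\end{conj}

Following the work of Navarro and Tiep \cite{NT11} on the block-free version, Sp\"ath \cite{Sp13} introduced a much stronger statement for simple groups, the inductive blockwise Alperin weight (BAW) condition.
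It asks for a bijection $\IBr(b)\to\Alp(b)$ which commutes with automorphisms and respects Clifford theory and the blocks of overgroups.

\paragraph{}
The condition is known in defining characteristic \cite{Sp13}, for alternating, Suzuki and Ree groups \cite{Ma14}, for types $G_2$ and ${}^3D_4$ \cite{Sch16}, for type $F_4$ \cite{AHL24,FYZ24} and for type $A$ \cite{FLZ23}.
Li \cite{Li21} proved it for $\PSp_{2n}(q)$ and odd $\ell\nmid q$, assuming that certain decomposition matrices are unitriangular, and Feng and Malle \cite{FM22} treated $\ell=2$.
Recently, B.~Zhang \cite{Zh26} removed the unitriangularity assumption by means of Conlon's theorem, and completed types $B$ and $C$ and the sporadic groups; see also \cite{FLZ26}.
For types $D$ and $E$, as far as we know, only special classes of blocks have been settled, as in \cite{FLZ19}.
Feng, Z.~Li and J.~Zhang \cite{FLZ22} reduced the problem to quasi-isolated blocks, under an assumption on Brauer characters which has now been proved by Feng and Wu \cite{FW26}.

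In another direction, the preprint \cite{OA26} proves the equality $|\IBr(b)|=|\Alp(b)|$ for all finite groups by a geometric method.
That theorem compares cardinalities only, and provides no equivariant bijection.
We show that it nevertheless suffices to finish the inductive programme.

\begin{mainthm}\label{mainthm-1}
Every finite non-abelian simple group satisfies the inductive blockwise Alperin weight condition for every prime $\ell$.
\end{mainthm}

The first half of the proof concerns arbitrary finite groups and does not use the classification.
Call a finite group $H$ \emph{$\ell$-hypoelementary} if $H/\rO_\ell(H)$ is cyclic.

\begin{mainthm}\label{mainthm-2}
Let $G\unlhd\Gamma$ be finite groups and $b$ a $\Gamma$-stable $\ell$-block of $G$.
If $\Gamma/GC_\Gamma(G)$ is $\ell$-hypoelementary, then $b$ has an iBAW bijection with respect to $\Gamma$.
\end{mainthm}

This covers $E_8(q)$ for all primes, and $E_7(q)$ and the groups of type $D$ without triality for $\ell=2$.
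For general $\Gamma$ we obtain, in addition, one identity for each commuting pair of automorphisms.
These identities alone do not determine the action on weights.
For quasi-isolated blocks, however, so few orbit types occur among the Brauer characters that the non-negativity of orbit multiplicities forces the two sides to agree.
Thus, in contrast with \cite{Li21}, we do not classify radical subgroups.
Weights are constructed explicitly for just one Lusztig series, in type $E_6$.

A reduction theorem of Mart\'inez, Rizo and Rossi \cite{MRR} then removes the hypothesis from Theorem \ref{mainthm-2}.

\begin{maincor}\label{maincor}
For any finite groups $G\unlhd\Gamma$, every $\Gamma$-stable $\ell$-block of $G$ has an iBAW bijection with respect to $\Gamma$.
\end{maincor}

We point out that \cite{OA26} and \cite{FW26} are preprints.
Their main results are quoted as Theorems \ref{thm:num} and \ref{thm:Ainf} and are not reproved here.

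The paper is organized as follows.
In \S\ref{sec:pre}, we state the results we rely on and express the inductive condition by cohomology classes.
The counting identities and Theorem \ref{mainthm-2} are proved in \S\ref{sec:count}.
In \S\ref{sec:action}, we study automorphisms acting on Brauer characters of groups of Lie type, and in \S\ref{sec:qi} we treat the quasi-isolated blocks.
Theorem \ref{mainthm-1} and Corollary \ref{maincor} are proved in \S\ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

\subsection{}\label{subsec:general}
Let $k=\overline{\F}_\ell$, and identify $k^\times$ with the group of complex roots of unity of $\ell'$-order.
A block of $G$ is a primitive central idempotent of $kG$.
A weight of $G$ is a pair $(R,V)$, where $R$ is an $\ell$-subgroup and $V$ is a simple projective $k[N_G(R)/R]$-module.
It belongs to a central idempotent $b$ if $\Br_R(b)V=V$, where $\Br_R$ is the Brauer homomorphism.
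We write $\Alp(b)$ for the set of $G$-classes of weights belonging to $b$, and identify $\IBr(b)$ with the set of simple $kGb$-modules.

For $z\in Z(kG)$ and $M\le G$, let $z|_M\in Z(kM)$ be the truncation of $z$ to $M$.
If $R$ is a normal $\ell$-subgroup of $M$, then $z|_M$ and $z|_{C_M(R)}$ act alike on every simple $kM$-module.
So the block of a weight can be read off by truncation to $N_G(R)$.
In particular, $\IBr(b)$ and $\Alp(b)$ are unchanged on passing to $G/\rO_\ell(G)$ and the image of $b$.

Let $G\unlhd\Gamma$ and let $b$ be a $\Gamma$-stable block.
An \emph{iBAW bijection with respect to $\Gamma$} is a $\Gamma$-equivariant bijection $\IBr(b)\to\Alp(b)$ such that, if $\varphi$ corresponds to a weight with subgroup $R$ and Brauer character $\psi$, then
\begin{equation}\label{equ:triples}
(\Gamma_\varphi,G,\varphi)\succeq_b(N_\Gamma(R)_\psi,N_G(R),\psi)
\end{equation}
is a block isomorphism of modular character triples; see \cite[\S3]{Sp17}.
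For \eqref{equ:triples} it suffices to have projective representations $\cP,\cP'$ associated with $\varphi,\psi$, with the same factor set, such that $\cP(c)$ and $\cP'(\Br_R(c))$ are the same scalar for every $G$-class sum $c$ in $\Gamma_\varphi$.
Indeed, this includes the condition on $C_\Gamma(G)$, and it gives matching central characters to the corresponding representations $\mathcal Q\otimes\cP$ and $\mathcal Q\otimes\cP'$ of intermediate groups.

The existence of an iBAW bijection depends only on the image of $\Gamma$ in $\Aut(G)$, by the butterfly theorem \cite[\S3]{Sp17}.
We call $b$ \emph{good} if such a bijection exists when this image is $\Aut(G)_b$.
A simple group satisfies the inductive BAW condition if all blocks of its universal $\ell'$-covering group are good, and central $\ell'$-subgroups in the kernel of a block may be factored out; see \cite[Theorem 4.4]{Sp17} and \cite[Remark 4.4]{BS22}.

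\begin{thm}[\cite{OA26}]\label{thm:num}
For every block $b$ of every finite group, $|\IBr(b)|=|\Alp(b)|$.
\end{thm}

\subsection{}\label{subsec:gLt}
Let $\bG$ be a simple simply connected algebraic group in characteristic $p\ne\ell$, with a Steinberg endomorphism $F$, and put $G=\bG^F$.
Let $E$ be the group of field and graph automorphisms of $G$.
Choose a regular embedding $\bG\le\tbG$ to which these automorphisms extend, and put $\tG=\tbG^F$.
In the next two theorems, $G$ is assumed to be the universal covering group of the simple group $G/Z(G)$.

\begin{thm}[\cite{FW26}]\label{thm:Ainf}
Every $\tG$-orbit in $\IBr(G)$ contains a character $x_0$ which satisfies $(\tG E)_{x_0}=\tG_{x_0}E_{x_0}$ and extends to $GE_{x_0}$.
\end{thm}

\begin{thm}[{\cite[Theorem 5.7]{FLZ22}}]\label{thm:Jordan}
Suppose that all quasi-isolated blocks of $\mathbf K^{F'}$ are good whenever $\mathbf K$ is simple and simply connected in characteristic $p$, its Dynkin diagram is a subdiagram of that of $\bG$, and $F'$ is a Steinberg endomorphism with $\mathbf K^{F'}/Z(\mathbf K^{F'})$ simple.
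Then $G/Z(G)$ satisfies the inductive BAW condition for $\ell$.
\end{thm}

In \cite{FLZ22} this is stated under Assumption 5.3 of that paper, which is supplied by Theorem \ref{thm:Ainf}, as noted in \cite{FW26}.

\subsection{}\label{subsec:ext}
Let $G\unlhd\Gamma$ be arbitrary and let $b$ be a $\Gamma$-stable block of $G$. Put
\[A=\Gamma/G,\qquad X=\IBr(b),\qquad Y=\Alp(b).\]
We rephrase \eqref{equ:triples} using Dade's theory of block extensions \cite{Da73}.

For $a\in A$, let $\cC_a$ be the space of elements of $k\Gamma b$ which centralize $G$ and are supported on the coset $a$.
The ring $\cC_1=Z(kGb)$ is local; let $\omega_b:\cC_1\to k$ be its residue map.
The $a$ for which $\cC_a$ contains a unit of $k\Gamma b$ form a normal subgroup $A[b]$ of $A$.
These homogeneous units, taken modulo $1+\ker\omega_b$, form a central extension $\cN$ of $A[b]$ by $k^\times$, on which $A$ acts.
Put
\[\oA=A/A[b].\]
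Since $gb$ is a homogeneous unit for $g\in C_\Gamma(G)$, the group $\oA$ is a quotient of $\Gamma/GC_\Gamma(G)$.

Represent $x\in X\sqcup Y$ by a pair $(R,V)$, with $R=1$ if $x\in X$.
Let $\Gamma(x)$ be the stabilizer of $V$ in $N_\Gamma(R)$, so that $\Gamma(x)/N_G(R)=A_x$.
Consider the pairs $(g,t)\in\Gamma(x)\times\GL(V)$ with $t\,n_V\,t^{-1}=(gng^{-1})_V$ for all $n\in N_G(R)$.
Modulo the pairs $(n,n_V)$, they form a central extension $\hA_x$ of $A_x$ by $k^\times$.

If $\hat a=(g,t)$ lies above $a$ and $c\in\cC_a$, then $(\Br_R(c)g^{-1})_V\,t$ commutes with $N_G(R)$, so it is a scalar $\lambda_x(c,\hat a)$.
This scalar is multiplicative in the pair $(c,\hat a)$, invariant under conjugation by $\hA_x$, and satisfies $\lambda_x(c,1)=\omega_b(c)$.
If $c$ is not a unit, then a power of $c$ lies in $\ker\omega_b$, and so $\lambda_x(c,\hat a)=0$.

Now let $c\in\cC_a$ be a unit, with $a\in A$ arbitrary.
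Then $\Br_R(c)\neq0$, so $a$ has a representative $g\in C_\Gamma(R)$.
The unit $\Br_R(c)g^{-1}$ shows that $g$ induces an inner automorphism of $kN_G(R)\Br_R(b)$.
Hence $a$ fixes $x$, and $\oA$ acts on $X$ and $Y$.
There is a unique $\iota_x(c)\in\hA_x$ above $a$ with $\lambda_x(c,\iota_x(c))=1$.
This defines an $A_x$-equivariant embedding $\iota_x:\cN\to\hA_x$.

For $H\le\oA$, an \emph{$H$-extension} will mean a central extension by $k^\times$ of the preimage of $H$ in $A$, together with an equivariant embedding $\iota$ of $\cN$ lying over $A[b]$, with $\iota(\alpha b)=\alpha^{-1}$ for $\alpha\in k^\times$.
Every $H$-fixed point $x$ gives an $H$-extension, also denoted by $x$.

The fibre product of two $H$-extensions $x,y$, modulo the diagonal copy of $\cN$, is a central extension of $H$ by $k^\times$. Denote its class by
\[\delta_H(x,y)\in \mathrm H^2(H,k^\times).\]
It is trivial exactly when $x$ and $y$ are isomorphic.
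We have $\delta_H(x,y)\delta_H(y,z)=\delta_H(x,z)$, and $\delta$ commutes with restriction and conjugation.
For fixed $x$, every class occurs as some $\delta_H(x,y)$, by taking Baer sums.

For commuting $a,c\in H$, let $\group{x,y}(a,c)\in k^\times$ be the commutator of lifts of $a$ and $c$ to this central extension.
If we fix preimages of $a,c$ in $A$, their lifts to $x$ have a commutator in $\cN$, and $\group{x,y}(a,c)=1$ means that $y$ gives the same element of $\cN$.
For abelian $H$, the commutator pairing identifies $\mathrm H^2(H,k^\times)$ with $\Hom(\wedge^2H,k^\times)$.

We call $b$ \emph{$H$-good} if there is an $H$-equivariant bijection $\Omega:X\to Y$ with $\delta_{H_x}(x,\Omega(x))=1$ for all $x\in X$.

\begin{lem}\label{lem:good}
If $b$ is $\oA$-good, then it has an iBAW bijection with respect to $\Gamma$.
\end{lem}
\begin{proof}
Let $y=\Omega(x)$, and let $j:\hA_x\to\hA_y$ be an isomorphism over $A_x$ with $j\iota_x=\iota_y$.
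Then $\lambda_x(c,\hat a)=\lambda_y(c,j(\hat a))$ for all $c\in\cC_a$: for units this follows from the definition of $\iota$, and otherwise both sides vanish.
A normalized section of $\hA_x\to A_x$ and its image under $j$ therefore define $\cP$ and $\cP'$ as in \S\ref{subsec:general}.
\end{proof}

\section{Fixed points on Brauer characters and weights}\label{sec:count}

We keep the notation of \S\ref{subsec:ext}.

\subsection{}
We first apply Theorem \ref{thm:num} relative to a normal subgroup.
As in \cite{NT11}, weights are sorted by their intersection with that subgroup.

\begin{lem}\label{lem:dz}
Let $M\unlhd L$ and let $e_0$ be the sum of the blocks of defect zero of $M$.
\begin{enumerate}[(1)]\setlength{\itemsep}{0pt}
\item If $Q\le L$ is an $\ell$-subgroup with $Q\cap M=1$, then every block of defect zero of $C_M(Q)$ is a summand of $\Br_Q(e_0)$.
\item A weight $(Q,V)$ of $L$ belongs to $e_0$ if and only if $Q\cap M=1$.
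\end{enumerate}
\end{lem}
\begin{proof}
(1) Such a block is also a block of $N_{MQ}(Q)=Q\times C_M(Q)$, with defect group $Q$.
By Brauer's first main theorem it occurs in $\Br_Q(B)$ for a block $B$ of $MQ$ with defect group $Q$.
The blocks of $M$ covered by $B$ have defect group $Q\cap M=1$, so $Be_0=B$.

(2) If $\Br_Q(e_0)\ne0$, then $\Br_{Q\cap M}(e_0)\neq0$ and so $Q\cap M=1$.
Conversely, if $Q\cap M=1$, then $C_M(Q)$ embeds as a normal subgroup in $N_L(Q)/Q$.
So $V$ is semisimple and projective over $C_M(Q)$, and (1) applies.
\end{proof}

For a central idempotent $e$ of $k\Gamma b$ and $x=(R,V)\in X\sqcup Y$, let $n_x(e)$ be the number of simple $kN_\Gamma(R)\Br_R(e)$-modules lying over $V$.

\begin{lem}\label{lem:relative}
We have $\sum_{x\in X/\Gamma}n_x(e)=\sum_{y\in Y/\Gamma}n_y(e)$.
\end{lem}
\begin{proof}
The left side is $|\IBr(e)|$, which is $|\Alp(e)|$ by Theorem \ref{thm:num}.
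Fix an $\ell$-subgroup $R$ of $G$.
Put $L=N_\Gamma(R)/R$ and $M=N_G(R)/R$, and let $\bar e$ be the image of $\Br_R(e)$ in $kL$.
If $Q\cap G=R$, then $N_\Gamma(Q)\le N_\Gamma(R)$.
So the classes of $e$-weights $(Q,V')$ with $Q\cap G$ conjugate to $R$ correspond to the classes of $\bar e$-weights of $L$ whose subgroup meets $M$ trivially.
By Lemma \ref{lem:dz} and Theorem \ref{thm:num}, their number is $|\IBr(\bar ee_0)|$.
Summing over the $\Gamma$-classes of $R$ gives the right side.
\end{proof}

\subsection{}
The sums in the next proposition are 2-character values in the sense of \cite{GK08}.

\begin{prop}\label{prop:pairs}
Let $H=\group{a,c}$ be an abelian $\ell'$-subgroup of $\oA$ and let $o$ be an $H$-extension. Then
\[\sum_{x\in X^H}\group{x,o}(a,c)=\sum_{y\in Y^H}\group{y,o}(a,c).\]
In particular, $|X^c|=|Y^c|$ for every $\ell'$-element $c\in\oA$.
\end{prop}
\begin{proof}
A subgroup of $A$ which is minimal among those mapping onto $H$ is an $\ell'$-group.
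So we may assume that $A$ is an $\ell'$-group and $\oA=H$.
Let $\hA_o$ be the group underlying $o$.
Choose a finite subgroup $A^*\le\hA_o$ mapping onto $A$, and put $\mu=A^*\cap k^\times$ and $\Gamma^*=\Gamma\times_AA^*$.
Then $G\unlhd\Gamma^*$.
Let $e_\mu\in k\mu$ be the idempotent of the inclusion character $\mu\to k^\times$.

Let $x=(R,V)\in X\sqcup Y$.
By Clifford theory, the simple $kN_{\Gamma^*}(R)e_\mu$-modules over $V$ correspond under induction to the modules $V\otimes W$ of $\Gamma^*(x)$.
Here $W$ is a simple module for $\hA_x\times_A\hA_o$ on which $(\alpha,\beta)\in k^\times\times k^\times$ acts as $\alpha^{-1}\beta$.
The diagonal copy of $\cN$ acts on $W$ through $A[b]$.
It acts trivially exactly when $W$ is a module for the twisted group algebra of $H_x$ given by $\delta_{H_x}(x,o)$.
We construct an idempotent which selects these modules.

For each $n\in A[b]$, choose a unit $c_n\in\cC_n$, scaled so that $\iota_o(c_n)\in A^*$.
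Let $c_n^*\in k\Gamma^*$ be obtained from $c_n$ by replacing each group element $g$ by $(g,\iota_o(c_n))$.
By the definition of $\iota_x$, the element $\Br_R(c_n^*)$ acts on $V\otimes W$ as $1\otimes(\iota_x(c_n),\iota_o(c_n))$.
Put
\[u=e_\mu\,|A[b]|^{-1}\sum_nc_n^*.\]
Then $\Br_R(u)$ acts on $V\otimes W$ as $1$ if $\cN$ acts trivially on $W$, and as $0$ otherwise.
The element $u$ centralizes $G$, and its $A^*$-conjugates arise from other choices of the $c_n$.
So their average is central in $k\Gamma^*$ and acts in the same way.
Let $e$ be the idempotent power of this average.

Thus $n_x(e)$ is the number of simple modules of the twisted group algebra, which is
\[|H_x|^{-1}\sum_{a',c'\in H_x}\group{x,o}(a',c').\]
Let $f(a',c')$ be the difference of the two sides of the proposition for the pair $(a',c')$.
Lemma \ref{lem:relative} for $\Gamma^*$ gives $\sum_{a',c'\in H}f(a',c')=0$.
By induction on $|H|$, only the pairs generating $H$ contribute.
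For these pairs, $f(a',c')$ depends only on $a'\wedge c'\in\wedge^2H$.
By changing $o$ we may multiply it by $\beta(a'\wedge c')$, for any $\beta\in\Hom(\wedge^2H,k^\times)$.
Fourier inversion on $\wedge^2H$ now gives $f(a,c)=0$.

For the last assertion, take $a=1$ and let $o$ be any fixed point of $c$, if there is one.
\end{proof}

\subsection{}
To reach non-cyclic $\ell$-groups of automorphisms, we combine the chains of Kn\"orr and Robinson \cite{KR89} with the filtration by defect groups of classes used in Brauer's theory of lower defect groups.

\begin{prop}\label{prop:hypo}
If $H\le\oA$ is $\ell$-hypoelementary, then $|X^H|=|Y^H|$ and $b$ is $H$-good.
\end{prop}
\begin{proof}
Every subgroup $U\le H$ is $\ell$-hypoelementary and has $\mathrm H^2(U,k^\times)=1$.
An $H$-set is determined by the numbers of fixed points of all subgroups, so it suffices to prove the equality.

By the Frattini argument, $H$ is the image of an $\ell$-hypoelementary subgroup of $A$.
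So we assume $G\le\Gamma_0\unlhd\Gamma$, with $P=\Gamma_0/G$ an $\ell$-group and $\Gamma/\Gamma_0=\group c$ an $\ell'$-group, and we prove $|\IBr(b)^\Gamma|=|\Alp(b)^\Gamma|$.
We allow $b$ to be any $\Gamma$-stable central idempotent.
The case $P=1$ follows from Proposition \ref{prop:pairs}.

For $M\le G$, let $b_M$ be the idempotent power of $b|_M$.
If an $\ell$-subgroup $Q$ of $\Gamma$ normalizes $M$, then $\Br_Q(b_M)=b_{C_M(Q)}$.
For $\Gamma'\le\Gamma$ with $\Gamma'G=\Gamma$, put
\[m(\Gamma')=|\IBr(b_{\Gamma'\cap G})^{\Gamma'}|,\qquad w(\Gamma')=|\Alp(b_{\Gamma'\cap G})^{\Gamma'}|.\]
For all other $\Gamma'$, put $m(\Gamma')=w(\Gamma')=0$.

Let $\sigma$ run over the chains $1=R_0<\dots<R_n$ of $\ell$-subgroups of $G$ with all $R_i\unlhd R_n$, and put $|\sigma|=n$.
Then $b_{G_\sigma}=\Br_{R_n}(b)$.
Define
\[S_m(\Gamma,G,b)=\sum_{\sigma/\Gamma}(-1)^{|\sigma|}m(\Gamma_\sigma),\]
and define $S_w$ in the same way from $w$.

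(1) \emph{$S_w(\Gamma,G,b)$ is the number of $\Gamma$-stable blocks of defect zero in $b$.}

Consider triples $(\sigma,R,V)$, where $(R,V)$ is a weight of $b_{G_\sigma}$.
Then $R\ge R_n$.
Append $R$ to $\sigma$ if $R>R_n$, and delete $R_n$ from $\sigma$ if $R=R_n\ne1$.
This is a $\Gamma$-equivariant sign-reversing involution on the triples with $R\neq1$, which proves (1).

(2) \emph{A local formula for $m$.}

Let $\Rey(G)$ be the set of elements of $Z(kG)$ whose coefficient at $g$ depends only on the class of $g_{\ell'}$.
It has two bases permuted by $\Gamma$.
One consists of the elements $\sum_g\operatorname{tr}(g^{-1},V)g$, for the simple modules $V$; each lies in the block of $V$.
The other consists of the sums $s_K=\sum_{g_{\ell'}\in K}g$, for the $\ell$-regular classes $K$.

Let $B$ be the Brauer quotient of $\Rey(G)$ at $P$, that is, the $P$-fixed points modulo relative traces from proper subgroups.
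By the first basis, $m(\Gamma)$ is the value at $c$ of the Brauer character of $Bb$.
By the second, $B$ has as a basis the $s_K$ with $K$ stable under $P$.

Let $\mathcal Q$ be the set of $\ell$-subgroups $Q$ with $QG=\Gamma_0$.
For $Q\in\mathcal Q$, the map $\Br_Q$ induces a map $B\to\Rey(C_G(Q))$ which intertwines $b$ and $b_{C_G(Q)}$.
If $K$ is $P$-stable and $g\in K$, the Sylow $\ell$-subgroups of $C_{\Gamma_0}(g)$ lie in $\mathcal Q$; call them the defect groups of $K$.
Let $B_i$ be the span of the $s_K$ with defect groups of order at most $\ell^i$.
It is the common kernel of the $\Br_Q$ with $Q\in\mathcal Q$ and $|Q|>\ell^i$, so it is stable under $b$.

By Sylow's theorem, $K\mapsto K\cap C_G(Q)$ maps the classes with defect group $Q$ bijectively to the $N_{\Gamma_0}(Q)$-classes of $\ell$-regular $g\in C_G(Q)$ with $\ell\nmid|C_{N_{\Gamma_0}(Q)}(g):Q|$.
Hence, for $|Q|=\ell^i$, the space $\Br_Q(B_i)$ depends only on $Q$ and the subgroup $N=N_\Gamma(Q)$.
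Denote it by $B(N,Q)$.
The quotient $B_i/B_{i-1}$ is the direct sum of these spaces over the $\Gamma_0$-classes of such $Q$.

The same description defines $B(N,Q)$ whenever $Q\unlhd N\le\Gamma$.
If $N\Gamma_0=\Gamma$, let $v(N,Q)$ be the value at $c$ of the Brauer character of $B(N,Q)\,b_{C_{N\cap G}(Q)}$.
Otherwise put $v(N,Q)=0$.
Applying the above to any $\Gamma'\le\Gamma$, we obtain
\[m(\Gamma')=\sum_{\{Q\in\mathcal Q\,:\,Q\le\Gamma'\}/\Gamma'}v(N_{\Gamma'}(Q),Q).\]

(3) \emph{If $b$ is a block of positive defect, then $S_m(\Gamma,G,b)=0$.}

By (2),
\begin{equation}\label{equ:chains}
S_m(\Gamma,G,b)=\sum_{Q\in\mathcal Q/\Gamma}\ \sum_{\{\sigma\,:\,Q\le\Gamma_\sigma\}/N_\Gamma(Q)}(-1)^{|\sigma|}\,v(N_\Gamma(Q)_\sigma,Q).
\end{equation}
The inner sum depends only on the alternating sum of the sets of $Q$-stable chains in the Burnside ring of $N_\Gamma(Q)$.
This element is unchanged if we allow all chains.
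Indeed, in either family the chains with $R_n$ not elementary abelian cancel equivariantly, using the Frattini subgroup of $R_n$ as in \cite[\S3]{KR89}.
So we may replace the poset of non-trivial $Q$-stable $\ell$-subgroups of $G$ by any $N_\Gamma(Q)$-homotopy equivalent poset.

If $Q\cap G\ne1$, this poset is contracted by $R\le R(Q\cap G)\ge Q\cap G$, and the inner sum vanishes.
If $Q\cap G=1$, then $R\mapsto C_R(Q)$ retracts it onto the poset of non-trivial $\ell$-subgroups of $C=C_G(Q)$, and $N_{\Gamma_0}(Q)=Q\times C$.
The inner sum is then zero unless $N_\Gamma(Q)\Gamma_0=\Gamma$.
In that case it equals
\[S_m(N_\Gamma(Q)/Q,\,C,\,\Br_Q(b)),\]
because it is the only surviving term of \eqref{equ:chains} for this triple.
This triple has $P=1$, so its $S_m$ equals its $S_w$.
The latter is zero by (1) and Lemma \ref{lem:dz}(1).
This proves (3).

We conclude by induction on $|G|$.
We may assume that $\rO_\ell(G)=1$ and that $b$ is a block of positive defect.
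Then $S_m=S_w=0$.
For $|\sigma|>0$ we have $G_\sigma<G$, so $m(\Gamma_\sigma)=w(\Gamma_\sigma)$.
Hence $m(\Gamma)=w(\Gamma)$.
\end{proof}

Theorem \ref{mainthm-2} follows from Proposition \ref{prop:hypo} and Lemma \ref{lem:good}.

\subsection{}
We record what these identities give for some other groups.
Put $\Delta(U)=|Y^U|-|X^U|$ for $U\le\oA$.
By Proposition \ref{prop:hypo}, $\Delta$ vanishes on cyclic subgroups.

Suppose that $\ell$ is odd and $H\le\oA$ is a Klein four group.
Then $\mathrm H^2(H,k^\times)$ has order $2$, so the $H$-fixed points fall into at most two classes, which we call \emph{signs}.
Two points $x,y$ have the same sign when $\delta_H(x,y)=1$.

\begin{lem}\label{lem:Klein}
In this situation the following hold.
\begin{enumerate}[(1)]\setlength{\itemsep}{0pt}
\item If $H$ has no regular orbit on $X$, or if at most one sign occurs in $X^H$, then $\Delta(H)\ge0$.
\item If some subgroup of order $2$ is not of the form $H_x$ with $x\in X$, then $\Delta(H)\le0$.
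\item If $\Delta(H)=0$, then each sign occurs equally often in $X^H$ and in $Y^H$, and $b$ is $H$-good.
\end{enumerate}
\end{lem}
\begin{proof}
Put $t=\Delta(H)/2$.
By Proposition \ref{prop:pairs}, $Y$ has $t$ more fixed points of each sign than $X$.
For each subgroup $C$ of order $2$, the equality $\Delta(C)=0$ shows that $Y$ has $t$ fewer orbits with stabilizer $C$.
Then $\Delta(1)=0$ shows that $Y$ has $t$ more regular orbits.
All three assertions follow.
\end{proof}

\begin{lem}\label{lem:S3}
Let $\fS_3\cong H\le\oA$.
If $H$ has no regular orbit on $X$ and none on $Y$, then $b$ is $H$-good.
This is the case if the sign character does not occur in $\Q X$, that is, if every point of $X$ is fixed by an involution.
\end{lem}
\begin{proof}
The sets $X$ and $Y$ have the same permutation character.
So in the Burnside ring they differ by a multiple of
\[[H/1]-2[H/C_2]-[H/C_3]+2[H/H].\]
Without regular orbits this multiple is zero.
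All subgroups of $H$ have trivial Schur multiplier, so $b$ is $H$-good.
Finally, the sign character occurs exactly in the orbits $H/1$ and $H/C_3$.
\end{proof}

\begin{lem}\label{lem:central}
Let $\oA=H\group c$, where $c$ is central and acts trivially on $X$.
Assume that $\group{x,x'}(c,a)=1$ for all $a\in\oA$ and $x,x'\in X^a$.
If $b$ is $H$-good, then it is $\oA$-good.
\end{lem}
\begin{proof}
As $\Delta(\group c)=0$, the element $c$ acts trivially on $Y$.
We claim that $\group{y,x}(c,a)=1$ for $x\in X^a$ and $y\in Y^a$.
For this we may replace $c$ and $a$ by their $\ell'$-parts.
Proposition \ref{prop:pairs} with $o=x$ then says that the $|Y^a|$ roots of unity $\group{y,x}(c,a)$ have sum $|X^a|=|Y^a|$.
So they all equal $1$.

A bijection $\Omega$ showing that $b$ is $H$-good is $\oA$-equivariant.
The central extension of $\oA_x=H_x\group c$ with class $\delta(x,\Omega(x))$ splits over $H_x$, and the lifts of $c$ are central in it.
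So its commutator subgroup meets $k^\times$ trivially.
As $k^\times$ is divisible, the extension splits.
\end{proof}

\section{The action of automorphisms on Brauer characters}\label{sec:action}

\subsection{}\label{subsec:setup}
In this section and the next, $\bG$ is as in \S\ref{subsec:gLt}, of type $B_n$, $C_n$ ($n\ge2$), $D_n$ ($n\ge4$), $E_6$ or $E_7$, and $G/Z(G)$ is simple.
In view of Theorem \ref{mainthm-2}, we assume that $\Out(G)$ is not $\ell$-hypoelementary.
Then $F=\phi F_p^f$, where $F_p$ is the standard Frobenius map and $\phi$ is a graph automorphism with $\phi^2=1$.
In types $B$ and $C$, the number $q=p^f$ is odd.
Moreover, either $\ell$ is a good prime for $\bG$, or
\begin{equation}\label{equ:bad}
(\bG,\ell)\in\{(D_4,2),\ (E_6,2),\ (E_6,3),\ (E_7,3)\}.
\end{equation}
Among these groups, only $D_4(2)$ and ${}^2E_6(2)$ have an exceptional Schur multiplier.

Let $\Sigma$ be the group of graph automorphisms commuting with $\phi$, so that $E=\Sigma\group{F_p}$.
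In types $D$ and $E_6$, fix an involution $\gamma\in\Sigma$.
Put $D=\tG/GZ(\tG)$ and $O=D\rtimes\Sigma\le\Out(G)$.
Define
\[F_0=\begin{cases}\gamma F_p&\text{in type $D_n$ with $n$ odd and $p\equiv3\bmod4$,}\\
\gamma F_p&\text{in type $E_6$ with $p\equiv2\bmod 3$,}\\
F_p&\text{otherwise.}\end{cases}\]
Then $F_0$ is central in $E$ and acts trivially on $Z(\bG)$.
So it is central in $\Out(G)=O\group{F_0}$.
For $D_4(2)$ and ${}^2E_6(2)$ it acts trivially on $G$.

Let $b$ be a block of $G$.
We apply \S\ref{subsec:ext} with $\Gamma=(\tG\rtimes E)_b$, and from now on \emph{$H$ denotes the image of $O_b$ in $\oA$}.

By \cite{BM89}, $b$ is a summand of the idempotent $e_s$ attached to a semisimple $\ell'$-element $s$ of the dual group $\bG^{*F}$.
If $s$ is quasi-isolated, then by \cite{Bo05} its order divides $4$ in types $B$, $C$, $D$, divides $6$ in type $E_6$, and divides $4$ or $6$ in type $E_7$.

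Choose an $\ell'$-element $\ts\in\tbG^{*F}$ above $s$, and put
\[X_s=\IBr(e_s),\qquad \tX=\IBr(\tG,e_{\ts}).\]
Let $\Lambda$ be the group of linear characters of $\ell'$-order of $\tG/G$.
Let $\cS$ be the stabilizer of $e_{\ts}$ in $\Lambda\rtimes E$, and put $\cS'=\cS\cap(\Lambda\rtimes\Sigma)$.
Clifford theory gives an equivariant bijection between $\tX/(\cS\cap\Lambda)$ and $X_s/D$.
Every $x\in X_s$ extends to $\tG_x$; see \cite{Ge93} or \cite[\S3]{FW26}.
So if $\ell\nmid|D|$ and $\tx\in\tX$ lies over $x$, then
\begin{equation}\label{equ:annihilator}
\Lambda_{\tx}=\Irr(D/D_x).
\end{equation}

\subsection{}\label{subsec:labels}
We recall the Jordan decomposition of $\cE(\tG,\ts)$ in combinatorial terms.
Let $\Phi$ be the root system of $\bG^*$, with Weyl group $W$ and extended Dynkin diagram $\tilde\Pi$.
View $\Aut(\tilde\Pi)$ as a subgroup of $\Aut(\Phi)$.
Represent the geometric class of $s$ by a point of the fundamental alcove, that is, by its Kac coordinates on $\tilde\Pi$; see \cite{Bo05}.
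The set $J$ of nodes with coordinate zero is a base for the roots of $C^\circ_{\bG^*}(s)$.
Let $w_J$ be the longest element of $W_J$.
The group
\[K=\{u\in\Aut(\Phi): u(s)=s,\ uJ=J\}\]
is the stabilizer of the coordinates in $\Aut(\tilde\Pi)$.
Its subgroup $K\cap W$ is the component group of $C_{\bG^*}(s)$, whose exponent divides the order of $s$.

The rational class of $s$ is specified by an element $v\in W\phi$ with $v(s^q)=s$ and $vJ=J$.
Let $\cU$ be the set of unipotent characters of $C^\circ_{\bG^*}(s)^F$, a group with diagram $J$ and twist $v$.
Duality identifies $\cS$ with
\[\{(u,i)\in\Aut(\Phi)\times\Z:\ u(s^{p^i})=s,\ uJ=J,\ uv=vu\}\,\big/\,\group{(v,f)}.\]
Here $(u,i)$ lies above the product of $F_p^i$ and the graph automorphism defined by $u$ (the opposite convention for duality inverts $F_p$, which affects nothing below).
In particular $\cS'=C_K(v)$, and $\cS\cap\Lambda=C_K(v)\cap W$ embeds in $\Irr(D)$ in the standard way.

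By \cite[Theorem 7.1]{DM90} and \cite[Theorem 3.1]{CS13}, Jordan decomposition is an $\cS$-equivariant bijection $\cE(\tG,\ts)\to\cU$, where $(u,i)$ acts on $\cU$ through the diagram automorphism $u|_J$.
This action is known \cite[\S4.5]{GM20}.
An automorphism of a simple factor fixes all its unipotent characters, unless the factor is an untwisted $D_{2m}$ and a non-trivial graph automorphism is involved.
For untwisted $D_4$, the orbits of $\fS_3$ have length $1$ or $3$.
In particular, $v$ and $-w_J$ act trivially on $\cU$.

Part (2) of the next lemma uses Conlon's theorem as in \cite{Zh26,FW26}.

\begin{lem}\label{lem:basic}
\begin{enumerate}[(1)]\setlength{\itemsep}{0pt}
\item The $\cS$-module $\Q\tX$ is a quotient of $\Q\,\cU$.
\item Assume that $\ell$ is a good prime or that all components of $J$ have type $A$.
Then $\cE(\tG,\ts)$ is a basic set for $e_{\ts}$, and $\tX\cong\cU$ as sets for every subgroup of $\cS$ which is a $2$-group or isomorphic to $\fS_3$.
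\end{enumerate}
\end{lem}
\begin{proof}
For good primes, $\cE(\tG,\ts)$ is a basic set by \cite[Theorem 5.1]{GH91}.
Assume \eqref{equ:bad}.
Write $\bC(\cdot)$ for centralizers in $\tbG^*$, which are connected, and $\chi^0$ for restriction to $\ell$-regular elements.
The lattice $\Z\tX$ is spanned by the $\chi^0$ with $\chi\in\cE(\tG,\ts t)$, where $t$ runs over the $\ell$-elements of $\bC(\ts)^F$.

Let $g$ be the greatest common divisor of the marks of those nodes at which $t$ has a non-zero Kac coordinate.
It divides the order of $t$.

If $g=1$, then $\bC(t)$ is a Levi subgroup, say dual to $\mathbf M$.
Then $\chi=\pm R_{\mathbf M}^{\tbG}(\hat t\nu)$ for some $\nu\in\cE(\mathbf M^F,\ts)$, and $\chi^0=\pm R_{\mathbf M}^{\tbG}(\nu)^0$.

If $g>1$, the diagram of $\bC(t)$ omits a node whose mark is divisible by $\ell$.
In the four cases of \eqref{equ:bad}, it is thus contained in $A_1^4$, $A_5A_1$, $A_2^3$, $A_5A_2$ respectively.
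So $\bC(\ts t)$ has type $A$, and $\chi$ is a rational combination of Deligne--Lusztig characters $R_{\bT}(\ts t)$.
Since $R_{\bT}(\ts t)^0=R_{\bT}(\ts)^0$, we obtain (1).

Now let $J$ have type $A$.
Then $\bC(\ts t)$ is a Levi subgroup of $\bC(\ts)$, and all characters concerned are uniform.
Let $\nu$ be the Jordan correspondent of $\chi$.
Expanding in Deligne--Lusztig characters gives $\chi^0=\pm\xi^0$, where $\xi\in\Z\cE(\tG,\ts)$ corresponds to $R_{\bC(\ts t)}^{\bC(\ts)}(\nu)$.
So $\cE(\tG,\ts)$ spans $\Z\tX$.

The function $R_{\bT}(\ts)^0$, extended by zero, is the average of the $R_{\bT}(\ts t)$ over the $\ell$-elements $t$ of $\bT^{*F}$.
Its projection to the span of $\cE(\tG,\ts)$ is therefore a non-zero multiple of $R_{\bT}(\ts)$.
This proves linear independence.

Thus $\Z\tX\cong\Z\,\cU$ under the hypothesis of (2).
By Conlon's theorem \cite[Theorem 3.5.5]{Bouc00}, the two sets are isomorphic for every subgroup which is $r$-hypoelementary for some prime $r$.
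\end{proof}

\begin{lem}\label{lem:involution}
Let $\bG$ have type $D_4$ or $E_6$.
Suppose that a subgroup $\fS_3\le\cS'$ fixes all nodes of $J$, except possibly for one orbit of length $3$.
Then every element of $\cU$, and every element of $\tX$, is fixed by an involution of this subgroup.
\end{lem}
\begin{proof}
The three nodes, if present, are either three components $A_1$ or the outer nodes of a component $D_4$.
As $v$ commutes with $\fS_3$, it fixes each of them.
In the first case, two of the three labels agree, because $A_1$ has only two unipotent characters.
In the second case, the orbits on $\cU$ have length $1$ or $3$.
So the sign character does not occur in $\Q\,\cU$, and by Lemma \ref{lem:basic}(1) it does not occur in $\Q\tX$.
\end{proof}

\subsection{}
Next we compute some commutator pairings.
Let $\rho$ be a representation affording $\tx\in\tX$.
We write elements of $\cS$ as $e\lambda$, with $e\in E$ and $\lambda\in\Lambda$, in such a way that $e\lambda$ fixes $\tx$ exactly when there is an operator $T$ with
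\[T\rho(h)T^{-1}=\lambda(h)\rho(e(h))\qquad(h\in\tG).\]
Let $x\in X$ lie below $\tx$, and let $g=he\in\Gamma_x$ with $h\in\tG$.
Then some $e\lambda\in\cS$ fixes $\tx$.
The operator $\rho(h)T$ preserves the summand of $\rho|_G$ affording $x$, and so defines a lift of $g$ to $\hA_x$.

The group $Z(\tG)$ acts by the same character $\omega$ on all members of $\tX$.
For $h\in zG$ with $z\in Z(\tG)$, the lift defined by $\rho(h)$ is $\omega(z)\iota_x(zb)$.
As an element of $\cN$, this does not depend on $x$.

\begin{lem}\label{lem:pairing}
Let $x,x'\in X$ lie below $\tx,\tx'\in\tX$.
Assume that both are fixed by $d\in\tG$ and by $g\in\tG e$, and that $d,g$ commute in $\Out(G)$.
If $e\lambda$ fixes $\tx$, $e\lambda'$ fixes $\tx'$ and $\lambda(d)=\lambda'(d)$, then $\group{x,x'}(g,d)=1$.
In particular this holds whenever $g\in\tG$.
\end{lem}
\begin{proof}
We have $[\rho(h)T,\rho(d)]=\lambda(d)\rho([g,d])$, and $[g,d]\in Z(\tG)G$.
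\end{proof}

\begin{prop}\label{prop:field}
Assume that $s$ is quasi-isolated, or that $G$ is $D_4(2)$ or ${}^2E_6(2)$.
If $b$ is $H$-good, then it is good.
\end{prop}
\begin{proof}
For the two exceptional groups $H=\oA$.
So let $s$ be quasi-isolated, and assume that Theorem \ref{thm:Ainf} applies.

By the list of orders in \S\ref{subsec:setup}, $s^p=s^{\pm1}$.
If $-1\notin W$, then $s^p=s$ when $F_0=F_p$, and $s^p=s^{-1}$ when $F_0=\gamma F_p$.
So in all cases one of $(1,1)$ and $(-w_J,1)$ defines an element $F_0\zeta$ of $\cS$.
This element is central in $\cS$ and acts trivially on $\cU$.
By Lemma \ref{lem:basic}(1), it acts trivially on $\tX$.

Thus $F_0$ stabilizes every $\tG$-orbit in $X_s$, and so it fixes the point $x_0$ of the orbit given by Theorem \ref{thm:Ainf}.
Being central in $\Out(G)$, it fixes the whole orbit pointwise.
Hence $F_0$ acts trivially on $X$, and $\oA=H\group{F_0}$.

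Let $g=he$ fix $x\in X$, and take $\tx$, $e\lambda$ and $T$ as above.
Let $T_0$ be the operator belonging to $F_0\zeta$.
Since $F_0\zeta$ and $e\lambda$ commute, $[T_0,T]$ is a scalar.
The point $x_0$ in the orbit of $x$ is fixed by $F_0$ and $e$, and it extends to $G\group{F_0,e}$.
So $T_0$ and $T$ commute on the summand affording $x_0$, and therefore $[T_0,T]=1$.
It follows that
\[[T_0,\rho(h)T]=\zeta(h)\rho(F_0(h)h^{-1}),\qquad F_0(h)h^{-1}\in Z(\tG)G.\]
The resulting element of $\cN$ does not depend on $x$.
Lemmas \ref{lem:central} and \ref{lem:good} complete the proof.
\end{proof}

\section{The inductive condition for quasi-isolated blocks}\label{sec:qi}

We show that $b$ is $H$-good under the hypothesis of Proposition \ref{prop:field}.
In types $B$, $C$ and $E_7$ we have $|O|\le2$, and Proposition \ref{prop:hypo} applies.
Types $D$ and $E_6$ remain.

\subsection{}
Let $\bG$ have type $D_n$.
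Put $O_1=D\group\gamma$, and let $H_1$ be the image of $(O_1)_b$ in $\oA$.
Then $H=H_1$ unless $G$ is an untwisted $D_4$.
If $q$ is even or $\ell=2$, then $b$ is $H_1$-good by Proposition \ref{prop:hypo}.

\begin{prop}\label{prop:D}
Let $q$ and $\ell$ be odd and let $s$ be quasi-isolated.
Then $b$ is $H_1$-good.
If $n$ is even and $|H_1|=8$, then moreover $\delta_U(x,y)=1$ for all $U\le H_1$, $x\in X^U$ and $y\in Y^U$.
\end{prop}
\begin{proof}
The diagram $\tilde\Pi$ has two ends, with two nodes at each.
Let $\tau_1,\tau_2$ be the transpositions of these pairs.
The preimage of $\group\gamma$ in $\Aut(\tilde\Pi)$ is a dihedral group $I$ of order $8$.
Its centre is $\group{\tau_1\tau_2}\le W$, while $\tau_1,\tau_2\notin W$.
The elements outside $\group{\tau_1,\tau_2}$ interchange the two ends.
The subgroup $I\cap W$ has order $4$, and is cyclic exactly when $n$ is odd.
By Lemma \ref{lem:basic}, $\tX\cong\cU$ as sets for $\cS_1=\cS'\cap I$.

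Put $v_0=v$ if $q\equiv1\bmod4$, and $v_0=-w_Jv$ otherwise.
Since $s^4=1$, we have $v_0\in K\cap I$ and $\cS_1=C_{K\cap I}(v_0)$.
Also $v_0$ acts trivially on $\tX$.
Since $-1\in W$ exactly when $n$ is even, we have $v_0\in W$ if $|D|=4$, and $v_0\notin W$ if $|D|=2$.

Let $\lambda_0$ be the unique $\gamma$-invariant character of $D$ of order $2$.
When it lies in $\cS$, it corresponds to $\tau_1\tau_2$.
We claim:
\begin{equation}\label{equ:ends}
\text{if $v_0\in\group{\tau_1,\tau_2}$ and $\lambda_0$ fixes $\tx\in\tX$, then $\tau_1,\tau_2$ lie in $\cS_1$ and fix $\tx$.}
\end{equation}
Indeed, $\tau_1\tau_2\in K$ means that the two coordinates at each end agree, so $\tau_1,\tau_2\in\cS_1$.
As $J\ne\tilde\Pi$, no component of $J$ meets both ends.
Also $v$ preserves the part of $J$ attached to each end.
Hence $\cU=\cU_1\times\cU_2\times\cU_3$, with $\tau_i$ acting only on $\cU_i$.
This proves \eqref{equ:ends}.

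(1) Assume $D=\group d$ has order $2$.
If $d$ does not fix $x\in X$, then $\lambda_0$ fixes $\tx$ by \eqref{equ:annihilator}.
The element $v_0$ lies above $\gamma$ and also fixes $\tx$, so $\gamma$ stabilizes the $D$-orbit of $x$.
By Theorem \ref{thm:Ainf}, $\gamma$ fixes $x$.
Thus neither $1$ nor $\group{d\gamma}$ is a stabilizer in $O_1$.
Either $H_1$ is cyclic, or Lemma \ref{lem:Klein} applies.

(2) Assume $|D|=4$ and $v_0$ interchanges the ends.
Then $\cS_1\le C_I(v_0)=I\cap W$, so $(O_1)_b\le D$.
We may assume that $H_1=D$ is a Klein four group.
By \eqref{equ:annihilator}, every $D_x$ lies in the kernel of the non-trivial character corresponding to $v_0$.
So $X^D$ is empty and at most one stabilizer of order $2$ occurs.
Lemma \ref{lem:Klein} applies.

(3) Assume $|D|=4$ and $v_0\in\group{\tau_1,\tau_2}$.
Now $O_1$ is dihedral of order $8$, with centre $\group z=\ker\lambda_0$.
Fix $d\in D\setminus\group z$.
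The maximal subgroups of $O_1$ are
\[D,\qquad V=\group{z,\gamma},\qquad M=\group{z,d\gamma}.\]
By \eqref{equ:annihilator}, \eqref{equ:ends} and Theorem \ref{thm:Ainf}, the stabilizer of $x\in X$ in $O_1$ is given up to conjugacy by the following table.
\[\begin{array}{l|l}
\Lambda_{\tx}&(O_1)_x\\\hline
\text{trivial}&D\text{ or }O_1\\
\text{contains }\lambda_0&V\text{ or }\group\gamma\\
\text{of order $2$, without $\lambda_0$ ($n$ even)}&\group d
\end{array}\]
In particular, $1$, $\group z$ and $M$ do not occur.
If $H_1$ is a Klein four group, then it is $O_1/\group z$ or a maximal subgroup of $O_1$, and Lemma \ref{lem:Klein} applies in both cases.
So assume $H_1=O_1$.

The table gives $X^z=X^D\cup X^V$ and $X^M=X^{O_1}$.
On the other side, $Y^z\supseteq Y^D\cup Y^V$ and $Y^M\supseteq Y^{O_1}$.
Since $\Delta(\group z)=0$, we get
\begin{equation}\label{equ:squeeze}
\Delta(D)+\Delta(V)\le\Delta(O_1)\le\Delta(M).
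\end{equation}

(3.1) Let $n$ be even.
Then $M$ is cyclic, so $\Delta(M)=0$.
By Lemma \ref{lem:pairing}, at most one sign occurs in $X^D$.

If $x\in X^V$, then $\tx$ is fixed by an element of $\cS_1\setminus W$.
That element is $\tau_1$ or $\tau_2$, or else has square $\tau_1\tau_2$.
By \eqref{equ:ends}, $\tx$ is fixed by $\tau_1$ or $\tau_2$ in any case.
If both of these lie in $\cS_1$, they differ by $\lambda_0$, and $\lambda_0(z)=1$.
So by Lemma \ref{lem:pairing}, at most one sign occurs in $X^V$.

Lemma \ref{lem:Klein}(1) gives $\Delta(D),\Delta(V)\ge0$, so all terms of \eqref{equ:squeeze} vanish.
Thus $X\cong Y$ as $O_1$-sets.
By Lemma \ref{lem:Klein}(3), all classes $\delta_D(x,y)$ and $\delta_V(x,y)$ are trivial.
Restriction from $\mathrm H^2(O_1,k^\times)\cong C_2$ to either Klein four subgroup is injective, as one sees in the dihedral group of order $16$.
Both assertions follow.

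(3.2) Let $n$ be odd.
Then $D$ is cyclic, so $\Delta(D)=0$.
By the table, $V$ has no regular orbit on $X$, and no point has stabilizer $\group{d\gamma}$ in $M$.
Lemma \ref{lem:Klein} gives $\Delta(V)\ge0\ge\Delta(M)$.
Again all terms of \eqref{equ:squeeze} vanish, and $X\cong Y$ as $O_1$-sets.

By Lemma \ref{lem:Klein}(3), we can match $X^{O_1}=X^M$ with $Y^{O_1}=Y^M$ so that signs for $M$ are preserved.
For matched points $\delta_{O_1}$ is then trivial, so signs for $V$ are preserved too.
Hence each sign for $V$ occurs equally often in $X^V\setminus X^{O_1}$ and in $Y^V\setminus Y^{O_1}$.
For $x$ in the former set, $\tx$ is fixed by $\tau_1$, so only one sign occurs there by Lemma \ref{lem:pairing}.
Thus any equivariant matching of these two sets has trivial $\delta_V$.
All other stabilizers are cyclic, so $b$ is $H_1$-good.
\end{proof}

\subsection{}
Next we take triality into account.

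\begin{prop}\label{prop:D4}
Let $G$ be an untwisted $D_4$, and assume that $s$ is quasi-isolated or $q=2$.
Then $b$ is $H$-good.
\end{prop}
\begin{proof}
We may assume that $H$ is not cyclic.
If $O_b$ is a $2$-group, it lies in $O_1$ after conjugating $b$, and we are done.
So let $3$ divide $|O_b|$.
Then $\cS'$ contains a $3$-cycle of $\Aut(\tilde\Pi)=\fS_4$.
Being the stabilizer of the coordinates, $K$ is $\fS_3$ or $\fS_4$.

We have $\cS'=K$.
If $q$ is even, this holds because $K\cap W=1$ and $\cS'$ maps onto $O_b=\Sigma$.
If $q$ is odd, the element $v_0$ of the previous proof lies in the normal four group of $\fS_4$ and commutes with a $3$-cycle, so it is trivial.
Lemma \ref{lem:involution} now shows that every point of $X_s/D$ is fixed by an involution of $\Sigma\cong\fS_3$.

If $D_b$ has trivial image in $\oA$, then $H\cong\Sigma$ and $X$ embeds in $X_s/D$, so Lemma \ref{lem:S3} applies.
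Otherwise $D$ embeds in $H$, and by the previous paragraph $H=O\cong\fS_4$.
Then $\Delta$ vanishes on $2$-subgroups, and all classes $\delta(x,y)$ are trivial on $2$-subgroups.
For odd $\ell$ this is Proposition \ref{prop:D}, and for $\ell=2$ it follows from Proposition \ref{prop:hypo}.
The Sylow $3$-subgroups of $O$ are cyclic, so it remains to show that $X\cong Y$ as $O$-sets.

Put $X_0=X^D$, and let $X_1$ be the set of regular $D$-orbits in $X$.
Define $Y_0,Y_1$ likewise.
These are $\Sigma$-sets.
As $X\cong Y$ for $O_1$, we have $|X_i|=|Y_i|$ and $|X_i^\gamma|=|Y_i^\gamma|$.

Let $\tau\in\Sigma$ have order $3$.
A point fixed by $\tau$ has stabilizer $1$ or $D$ in $D$, and a $\tau$-stable regular $D$-orbit contains exactly one such point.
So $|X^\tau|=|X_0^\tau|+|X_1^\tau|$, and similarly for $Y$.
Thus $X_0\sqcup X_1$ and $Y_0\sqcup Y_1$ have the same permutation character, and it does not contain the sign character.
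All four sets therefore consist of orbits of length $1$ and $3$.
Such a set is determined by the numbers of fixed points of $1$ and $\gamma$, so $X_i\cong Y_i$.

Up to conjugacy, the subgroups still to be considered are $\Sigma$, $D\group\tau$ and $O$.
Their numbers of fixed points on $X$ are $|X_0^\Sigma|+|X_1^\Sigma|$, $|X_0^\tau|$ and $|X_0^\Sigma|$.
The same formulas hold for $Y$, so $X\cong Y$.
\end{proof}

\subsection{}
Finally, we consider type $E_6$.

\begin{prop}\label{prop:E6}
If $\bG$ has type $E_6$, then every block $b$ is $H$-good.
\end{prop}
\begin{proof}
By Proposition \ref{prop:hypo}, we may assume that $H=O\cong\fS_3$ and $\ell\ne3$.
Then $G=E_6^\varepsilon(q)$ with $q\equiv\varepsilon\bmod3$, where $\varepsilon=-1$ stands for the twisted group.
If $D$ acts trivially on $X$, then it does so on $Y$, and Lemma \ref{lem:S3} applies.
Otherwise \eqref{equ:annihilator} gives $\cS'=K=\Aut(\tilde\Pi)\cong\fS_3$.

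If $J$ is not of type $A_2^3$, Lemma \ref{lem:involution} shows that every $D$-orbit in $X$ is $\gamma$-stable.
Each such orbit has odd length, so it contains a $\gamma$-fixed point, and Lemma \ref{lem:S3} applies again.

So let $J$ have type $A_2^3$.
Then $s$ has order $3$.
As $v$ centralizes $K$, it equals $1$ or $-w_J$ according as $\varepsilon=1$ or $-1$.
So the connected centralizer of $s$ has rational type $A_2^\varepsilon(q)^3$.
The set $\cU$ consists of the triples of partitions of $3$, and $\cS'$ permutes the entries.
By Lemma \ref{lem:basic}(2), $\tX\cong\cU$.

Since $\gamma$ stabilizes $b$ and inverts $Z(G)$, we may view $b$ as a block of $S=G/Z(G)$.
Let $\bL=\tbG/Z(\tbG)$ and $L=\bL^F$, so that $L/S=D$.
We may take $\ts$ to be a $3$-element of $\bL^{*F}$, and view $e_{\ts}$ as an idempotent of $kL$.
Then $\cS'=\Lambda_0\rtimes\group\gamma$ with $\Lambda_0=\Irr(D)$.
Put $Y_s=\Alp(e_s)$ and $\tY=\Alp(L,e_{\ts})$.

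As $|L:S|=3\neq\ell$, Clifford theory identifies $\tY/\Lambda_0$ with $Y_s/D$.
Orbits of length $1$ on one side correspond to orbits of length $3$ on the other, and each $\gamma$-stable orbit has exactly one $\gamma$-fixed point.
The same holds for $\tX$ and $X_s$.
By Proposition \ref{prop:hypo}, $X_s$ and $Y_s$ have the same permutation character.
Hence $\tY$ has the same permutation character as $\cU$:
\[|\tY|=27,\qquad|\tY^\gamma|=9,\qquad|\tY^{\Lambda_0}|=3.\]
The three points of $\cU^{\Lambda_0}$ are fixed by $\gamma$, so $O$ has no regular orbit on $X_s$.
By Lemma \ref{lem:S3}, it suffices to show that $\gamma$ fixes $\tY^{\Lambda_0}$ pointwise.
For this it is enough to find two $\cS'$-fixed points in $\tY$.

Let $e$ be the order of $\varepsilon q$ modulo $\ell$.
The characters in $\cE(L,\ts)$ are uniform, so their Jordan decomposition commutes with Lusztig induction.
For $\ell\ge5$, \cite[Theorem 4.1]{CE99} therefore shows that two triples label characters in the same block exactly when their corresponding entries have the same $e$-cores.

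The centralizer of $\ts$ contains maximal tori having the same type in all three factors.
Let $(\bT_i,\theta_i)$, $i=1,2,3$, be the dual pairs in $\bL$, and put $T_i=\bT_i^F$ and $N_i=N_L(\bT_i,\theta_i)$:
\[\begin{array}{c|ccc}
i&1&2&3\\\hline
|T_i|&(q-\varepsilon)^6&(q^2-1)^3&(q^2+\varepsilon q+1)^3\\
N_i/T_i&\fS_3^3&C_2^3&C_3^3
\end{array}\]
The $L$-class of each pair is $\cS'$-stable.
Put $R_i=\rO_\ell(T_i)$.
If $C_{\bL}(R_i)=\bT_i$, then $(R_i,\theta_i)$ is a Brauer pair for $e_{\ts}$ by \cite[Theorem 3.2]{BM89}.
In that case every defect zero character of $N_i/R_i$ over $\theta_i$ induces to a weight in $\tY$.

(1) Assume $e\notin\{1,3\}$.
Here we argue directly with $b$.
As $D$ acts non-trivially on $X$, the block of $L$ covering $b$ is unique and $\Lambda_0$-stable.
So the three entries of any of its labels have the same $e$-core.
At most two partitions of $3$ share an $e$-core, so each label is fixed by an involution.
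By Lemma \ref{lem:basic}(2), the same is true of the Brauer characters of this block.
So every $D$-orbit in $X$ is $\gamma$-stable, and Lemma \ref{lem:S3} applies.

(2) Assume $e=3$.
Then $\ell\ge7$, the group $R_3$ is a Sylow $\ell$-subgroup of $L$, and $C_{\bL}(R_3)=\bT_3$.
The idempotent $e_{\ts}$ is a single block.
Its defect group is $R_3$, since its semisimple character has $\ell'$-degree.
So $\tY$ is identified with $\Irr(N_3\mid\theta_3)$.
As this set has $27$ elements, it consists of the linear extensions of $\theta_3$.
It is thus an affine space over $\Irr(N_3/T_3)\cong\F_3^3$, and $\cS'$ acts on it by affine maps.

A generator $\lambda$ of $\Lambda_0$ has three fixed points.
They form a line, and the linear part of $\lambda$ is a single Jordan block.
As $\gamma$ inverts $\lambda$, it acts on the factors of the invariant flag by scalars $\eta,-\eta,\eta$.
Since $\gamma$ has nine fixed points, $\eta=1$.
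So $\gamma$ acts on the line $\tY^{\Lambda_0}$ as a translation, and this translation is trivial because $\gamma^2=1$.

(3) Assume $e=1$; this includes $\ell=2$.
Then $R_1$ contains all elements of order $\ell$ of $\bT_1$.
No root is trivial on the group they generate, and $W$ acts faithfully on that group, so $C_{\bL}(R_1)=\bT_1$.

The character $\theta_1$ has $3$-power order, while the Schur multiplier and the abelianization of $\fS_3^3$ are $2$-groups.
So $\theta_1$ has a unique extension $\theta'$ to $N_1$ of $3$-power order.
Let $\xi$ be the unique irreducible character of $N_1/T_1$ of degree $8$.
Then $\theta'\xi$ gives a weight, which is $\cS'$-fixed by uniqueness.
If $\ell\ge5$, then $\theta'$ gives a second one.

Now let $\ell=2$.
Take $i=1$ if $q\equiv\varepsilon\bmod4$, and $i=2$ otherwise.
Then $R_i=Q_1\times Q_2\times Q_3$, where $Q_j$ is the Sylow $2$-subgroup of a maximal torus in the $j$-th factor $\SL_3^\varepsilon(q)$ of a subgroup of type $A_2^3$.

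We check that $C_{\bL}(R_i)=\bT_i$ also for $i=2$.
In this case a generator of $Q_j$ has three distinct eigenvalues, none equal to $1$.
So centralizing $Q_1,Q_2,Q_3$ in turn gives Levi subgroups of types $A_2^2$, $A_2$ and $\emptyset$.
Each centralizer is connected, because the fundamental groups of the derived subgroups involved have odd order.

Let $P$ be a Sylow $2$-subgroup of $N_i$.
The pair $(R_i,\theta_i)$ lies in a Brauer pair $(P,e_P)$ of an $\cS'$-stable block $\tilde b$.
We have $|P|=8|R_i|=|C_{\bL^*}(\ts)^F|_2$.
All characters in $e_{\ts}$ have degree divisible by $|L:P|_2$, so $P$ is a defect group of $\tilde b$.

The group $P/R_i\cong C_2^3$ has generators $w_1,w_2,w_3$, where $w_j$ acts only on $Q_j$ and $|Q_j:C_{Q_j}(w_j)|\ge4$.
So an abelian subgroup of $P$ whose image in $P/R_i$ has order $2^r$ has order at most $2^r4^{-r}|R_i|$.
Hence $R_i$ is characteristic in $P$, and $N_L(P,e_P)\le N_i$.
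Sylow $2$-subgroups of $N_i/T_i$ are self-normalizing, so
\[N_L(P,e_P)\le N_{PT_i}(P)=PC_{T_i}(P).\]
Thus $\tilde b$ has inertial index $1$, and it has exactly one class of weights with subgroup $P$.
This is the second $\cS'$-fixed point.
\end{proof}

\section{Proof of Theorem \ref{mainthm-1}}\label{sec:main}

Let $\bG$ be simple and simply connected of type $B$, $C$, $D$, $E_6$ or $E_7$, with $G/Z(G)$ simple and $\ell\neq p$.
Then every quasi-isolated block of $G$ is good.
If $\Out(G)$ is $\ell$-hypoelementary, this is Theorem \ref{mainthm-2}.
Otherwise it follows from Proposition \ref{prop:field} and \S\ref{sec:qi}.
In type $A$, all blocks are good by \cite{FLZ23}; see also \cite[\S3]{Zh26}.
So the hypothesis of Theorem \ref{thm:Jordan} holds for all these types.

Now let $S$ be a finite non-abelian simple group.
If $\Out(S)$ is $\ell$-hypoelementary, we apply Theorem \ref{mainthm-2} to the blocks of its universal $\ell'$-covering group.
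This includes the sporadic groups, the Tits group, the alternating groups of degree other than $6$, the Suzuki and Ree groups, and types $G_2$, ${}^3D_4$, $F_4$ and $E_8$.
Groups of Lie type in characteristic $\ell$ are covered by \cite[Theorem C]{Sp13}.
The linear and unitary groups, among them $\operatorname{PSL}_2(9)$, are covered by \cite[Theorem 1]{FLZ23}.
Theorem \ref{thm:Jordan} settles all other groups, except for $D_4(2)$ and ${}^2E_6(2)$.

For these two groups $\Out(S)\cong\fS_3$, so we may assume $\ell\ge5$.
Their Schur multipliers are $C_2^2$ and $C_2^2\times C_3$, and no non-trivial character of the multiplier is fixed by $\Out(S)$.
So a block of the covering group with non-trivial central character has cyclic stabilizer in $\Out(S)$, and it is good by Theorem \ref{mainthm-2}.
The remaining blocks are blocks of $S$.
They are good by Propositions \ref{prop:field}, \ref{prop:D4} and \ref{prop:E6}.
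This proves Theorem \ref{mainthm-1}.

\paragraph{}
By \cite{MRR}, the conclusion of Corollary \ref{maincor} holds for $G$ as soon as it holds for the covering groups of the non-abelian simple groups involved in $G$.
Theorem \ref{mainthm-1} gives it for covering groups with centre of $\ell'$-order, and iBAW bijections lift through central $\ell$-subgroups \cite[\S2]{Zh26}.
This proves Corollary \ref{maincor}.

\end{document}
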